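\documentclass[reqno,11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal G}\newcommand{\X}{\mathcal X}\newcommand{\U}{\mathcal U}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1.}}

\begin{document}
\title[Scaling limit of the planar random field Ising ground state]{Scaling limit and rotational invariance for the ground state of the planar random field Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the ground state of the two-dimensional Random Field Ising Model (RFIM), viewed on the scale of its correlation length, converges as the strength of the Gaussian disorder tends to zero. The limit is a non-trivial random two-coloring of the plane and a measurable function of white noise. Its law is invariant under all rotations, although the lattice is not. The same limit arises from the isotropic continuum model of Ried and Wagner, and from every surface tension that is invariant under a quarter turn.
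\end{abstract}
\maketitle

\section{Introduction}

An arbitrarily weak random field destroys the ferromagnetic order of the two-dimensional Ising model. This was predicted by Imry and Ma \cite{IM} and proved by Aizenman and Wehr \cite{AW}; correlations even decay exponentially \cite{DX,AHP}. For small disorder strength $\eps$, the ground state of the RFIM therefore consists of very large domains of either sign. Ding and Wirth \cite{DW} showed that boundary conditions are forgotten on a length whose logarithm is of order $\eps^{-4/3}$. Ried and Wagner \cite{RW} took up the geometry of the domain walls. For an isotropic continuum energy they proved flatness on scales $L$ with $\log L\lesssim\eps^{-4/13}$. They left open the larger scales and the anisotropic energy of the lattice model.

In this article we describe the ground state on the scale of the domains themselves, both on the lattice and in the continuum. We consider local minimizers $m:\R^2\to\{\pm1\}$ of
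\begin{equation}\label{energy}
E(m,U)=\int_{\overline U}\Phi(\nu)\,|\nabla m|-\eps\int_U\xi_1\,m .
\end{equation}
Here $\Phi$ is any norm invariant under the rotation by $\pi/2$, and $\xi_\ell$ is a white noise $\xi$ regularized on scale $\ell$, see Section~\ref{noise}. Write $P_\Phi$ for the $\Phi$-perimeter and $Q_L$ for the centered square of side $L$. We define the correlation length $L_\eps$ as the inverse of the energy gained per unit area:
\[
\frac1{L_\eps}:=\lim_{L\to\infty}\frac1{L^2}\,\E\max_{M\subset Q_L}\Big(\int_M\xi_1-\frac1\eps P_\Phi(M)\Big).
\]
In units of $L_\eps$, minimizing \eqref{energy} is the same in law as maximizing, over $M=\{m=1\}$,
\begin{equation}\label{gain}
\G(M):=\int_M\xi_\ell-\frac1\eps P_\Phi(M),\qquad \ell:=1/L_\eps .
\end{equation}
This realizes all $\eps$, $\Phi$ and regularizations on the probability space of one white noise.

\begin{theorem}\label{main}
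There is a random function $m_*:\R^2\to\{\pm1\}$, measurable with respect to $\xi$, such that the following holds for every $\Phi$ and every regularization as above.
\begin{enumerate}
\item[(i)] As $\eps\to0$ we have $\log L_\eps\sim\eps^{-4/3}$, and all local minimizers of the rescaled problem \eqref{gain} converge to $m_*$ in $L^1_{\rm loc}(\R^2)$, in probability.
\item[(ii)] For every isometry $g$ of the plane, $m_*[\pm\xi\circ g]=\pm m_*[\xi]\circ g$ almost surely. Both phases of $m_*$ have infinite area almost surely.
\item[(iii)] For every bounded open convex $U$, the maximum $F(U):=\max_{M\subset U}\G(M)$ converges in $L^1(\P)$, and the indicator of the maximizer converges in $L^1(U)$ in probability. The limits depend neither on $\Phi$ nor on the regularization.
\end{enumerate}
\end{theorem}

We write $a\lesssim b$ for $a\le Cb$, and $a\sim b$ for $a\lesssim b\lesssim a$. Constants may depend on the regularizations, and in (i) on $\Phi$. For the lattice model we obtain:

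\begin{corollary}\label{cor}
Let $\sigma^\eps$ be the infinite-volume ground state of $-\sum_{x\sim y}\sigma_x\sigma_y-\eps\sum_xh_x\sigma_x$ on $\Z^2$, with independent standard Gaussians $h_x$. Then $x\mapsto\sigma^\eps_{\lfloor L_\eps x\rfloor}$ converges in law in $L^1_{\rm loc}$ to $m_*$. Moreover $\E[\sigma^\eps_0\sigma^\eps_{\lfloor L_\eps x\rfloor}]\to\mathcal C(|x|)$, where $\mathcal C$ is continuous, $\mathcal C(0)=1$ and $\mathcal C(\infty)=0$.
\end{corollary}

Theorem~\ref{main} gives a meaning to the ill-posed problem ``perimeter plus white noise''. The difficulty is that this problem is critical. Each of the $\eps^{-4/3}$ dyadic scales below $L_\eps$ contributes to the energy of a wall at order one, while the theorem requires the total up to $o(1)$. Any anisotropy has to disappear to the same precision.

The length $L_\eps$ is defined implicitly, and we obtain no rate of convergence. We do not treat positive temperature, non-Gaussian fields, or the sharp Fourier cut-off that is also allowed in \cite{RW}.

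\subsection{Assumptions on the noise}\label{noise}
We write $\xi_\ell=\Pi\xi$ and allow two choices.

\textit{Discretized white noise.} $\Pi$ averages over the cells of $\ell\Z^2$, as in \cite{RW}.

\textit{Mollified white noise.} $\Pi$ is the convolution with $\ell^{-2}\rho(\cdot/\ell)$, where $\rho\in C_c^\infty(B_1)$ is a probability density invariant under the rotation by $\pi/2$.

In both cases $\Pi$ is a self-adjoint contraction on $L^2$ of range at most $2\ell$.

\subsection{Local minimizers and the lattice model}\label{lattice}
A local minimizer is a function $m:\R^2\to\{\pm1\}$ of locally bounded variation whose energy is not lowered by any change in a bounded set. The model of \cite{RW} has $\Phi=|\cdot|$. The RFIM has $\Phi(\nu)=|\nu_1|+|\nu_2|$ and discretized noise. Indeed, averaging over cells does not increase this total variation. By the coarea formula, the maximum $F(U)$ in a lattice square is therefore attained by a union of cells.

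\subsection{Related literature}
\textit{The zero-temperature problem.} The geometrically linearized model was studied in \cite{OPW,DEP,OP}. Otto and Palmieri \cite{OP} determined its energy up to $O(1)$ per unit length and suggested that its cut-off might be removable. For isotropic curves, Cheng, Otto and Palmieri \cite{COP} found the leading order of the largest ratio between white noise and length, and proved superconcentration. These are the closest results to ours. They do not give convergence of minimizers and do not concern lattice energies.

\textit{The critical temperature.} A different continuum RFIM arises by perturbing the critical Ising model \cite{CSZ,BS}. There the limit is built on the scaling limit of the pure model and inherits its symmetries.

\textit{Methods.} We coarse-grain curves and their winding numbers as in \cite{COP}. Bounding height and energy fluctuations by each other follows \cite{DEP,OPW}. Lemma~\ref{greedy} is a variant of the greedy lattice animal bound \cite{CGGK}. Proposition~\ref{rigid} adapts the uniqueness proof for the Liouville quantum gravity metric: the optimal constants of Gwynne and Miller \cite{GM} and the counting argument of Ding and Gwynne \cite{DG}; see also \cite{BK}. That monotonicity and affine invariance single out affine curve shortening goes back to \cite{AGLM}. Our reflection argument is modeled on Aleksandrov's method for curvature flows \cite{CG}.

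\section{Strategy of proof}

We compare different models that are driven by the same white noise. The large-scale noise then cancels, so that an ordering of two models passes from small to large scales without loss. Comparing a model with its reflections gives isotropy. Comparing it with dilations of another model gives convergence.

\subsection{A priori ingredients}
A \emph{model} is a functional \eqref{gain}, possibly with $\Phi$ and $\Pi$ conjugated by an isometry. We absorb $1/\eps$ into $\Phi$ and write $\zeta=\Pi\xi$. By the choice of $\ell$, the energy density $f:=\lim L^{-2}\E F(Q_L)$ equals $1$. To a small scale $r$ we attach
\[
t_r:=\log(1/r),\qquad\theta_r:=t_r^{-1/2},\qquad u_r:=r\,t_r^{-1/4},
\]
and drop the index when it is clear. The effective surface tension will be of order $t^{3/4}$, the typical turning angle $\theta$, and the energy fluctuation $u$.

For a rectifiable curve $\gamma$ from $x$ to $y$, let $w_\gamma$ be the winding number of $\gamma$ closed by a segment. Put $e(\gamma):=\int\Phi(\dot\gamma)-\int w_\gamma\zeta$. If $\gamma$ is cut into arcs $\gamma_j$ and $p$ is the inscribed polygon, then
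\begin{equation}\label{concat}
e(\gamma)=\sum_je(\gamma_j)-\int w_p\,\zeta .
\end{equation}
The last term is a sum over a fan of triangles. With a large constant $K$, define
\[
D(x,y):=\inf\{e(\gamma):\ \operatorname{diam}\gamma\le K|x-y|,\ \|w_\gamma\|_2\le K|x-y|\}.
\]
This is a $K|x-y|$-Lipschitz function of $\xi$, so it has Gaussian concentration. With the origin at a lattice vertex, put $\mu(v):=\E D(0,v)$ and $\tau(r):=\mu(re_1)/r$. The function $\mu$ is invariant under the rotation by $\pi/2$.

\begin{proposition}[Geodesics]\label{apriori}
There is $r_0>0$ such that for $\ell\le r\le r_0$ and $L\ge1$ the following holds in $B_L$ on an event $G$ with $\P(G^c)\lesssim L^2\exp(-ct_r^{9/8})$. Let $s\le r$ and $t=t_{\max(s,\ell)}$.
\begin{enumerate}
\item[(a)] Every curve of diameter $s$ has $e(\gamma)\gtrsim t^{3/4}(s+\|w_\gamma\|_1/s)$.
\item[(b)] If $|x-y|=s$, then $D(x,y)\lesssim t^{3/4}s$, and $D(x,y)$ is the minimum of $e$ over all curves from $x$ to $y$ of diameter at most $Kr$. Minimizers, called geodesics, have diameter $\lesssim s$, and their subarcs are geodesics. A geodesic within distance $h$ of $[x,y]$ has $\|w_\gamma\|_2^2\lesssim sh$.
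\item[(c)] If $s\ge\sqrt\ell$, then $|\int_T\zeta|+|D(x,y)-\mu(y-x)|\lesssim t^{9/16}s$ for all triangles $T$ and pairs $x,y$ of diameter at most $s$.
\item[(d)] Let $s\ge\sqrt\ell$ and let $M$ be polygonal. Its boundary can be cut into arcs of diameter $\lesssim s$, each of which is a whole loop or has endpoints at a distance in $[s,3s]$. Their total energy $\Sigma$ satisfies $\G(M)+\Sigma/4\lesssim t^{9/16}|M|/s$. Moreover $1_M$ is within $Cs\Sigma t^{-3/4}$ in $L^1$ of a function that is constant on the squares of a grid of mesh $\sim s$.
\end{enumerate}
\end{proposition}

\textit{Order of limits.} From now on, except in Lemma~\ref{cut} and the proof of Proposition~\ref{apriori}, we fix sequences of models with $\ell\to0$. Scales are small but are fixed first, and $\ell$ is then as small as needed. By Dudley's bound, $\int_T\zeta\to\xi(T)$ in probability, uniformly over the triangles in a bounded set. So the last term of \eqref{concat} is the same for all models, up to errors that vanish with $\ell$. We do not write these errors, nor those caused by the lattice in translation invariance. Pathwise statements are made on $G$, for a large multiple of the top scale $r$ and for all models involved. They pass to expectations up to errors $O(re^{-t_r})$, which we also omit.

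A \emph{sub-chord} of a curve is an ordered pair of its points. If $x=x_0,\dots,x_n=y$ are successive points of a geodesic of model $1$, then \eqref{concat} gives the basic inequality
\begin{equation}\label{sub}
(D_0-D_1)(x,y)\le\sum_j(D_0-D_1)(x_j,x_{j+1}).
\end{equation}
It also applies to dilated models, where $\ell$ is multiplied by a constant. Likewise it applies to the \emph{affine copies} $D^g(x,y):=D(gx,gy)[\det g\cdot\xi\circ g^{-1}]$, where $|\det g|=1$. The mean of $D^g$ is $\mu\circ g$.

We measure anisotropy by
\[
\omega(r):=\limsup_{\ell\to0}\sup_{|v|=|v'|\le r}|\mu(v)-\mu(v')|,\qquad
\alpha(r):=t_r^{-3/16}+\sup_{s\le Kr}\frac{\omega(s)}{s\,t_s^{3/4}} .
\]
A sequence of models is \emph{flat} if $\alpha(r)\lesssim t_r^{-3/16}$ for small $r$.

\subsection{Stochastic ingredients}
A \emph{chord at scale $s$} is a pair $(x,y)$ with $s/2\le|x-y|\le s$. A \emph{box at scale $s$} is a $2s\times s\theta_s$ rectangle in any position. For a function $V$ of such chords, $V(B)$ is its supremum over the chords in the box $B$. It is \emph{local} if it depends only on the noise within distance $O(s)$. For one model, respectively two models, put
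\[
Z_s(x,y):=\frac{\big|D(x,y)-\tau(s)|x-y|\big|}{u_s},\qquad
\Delta_s(x,y):=t_s^{1/4}\,\frac{(D_0-D_1)(x,y)}{|x-y|}.
\]
We truncate both at $\pm Ct_s$, which changes nothing on $G$. With $\|V\|_*:=\sup_{p\ge1}p^{-9/10}\|V\|_{L^p(\P)}$, let
\[
z(s):=2+\limsup_{\ell\to0}\sup_B\|Z_s(B)\|_*,\qquad \X(r):=t_r\sup_{s\le Kr}z(s)/t_s .
\]
Then $2\le\X(r)\lesssim t_r$, and $\X(s)\le\X(r)t_s/t_r$ for $s\le r$.

\begin{proposition}[Fluctuations]\label{fluct}
For a flat model and a box $B$ at scale $r$,
\[
\big\|1_G\,|D-\mu|(B)\big\|_*\lesssim\X(r)^{1/2}u_r,\qquad z(r)\lesssim\omega(r)/u_r+\X(r)^{19/20}.
\]
\end{proposition}

Fix any direction and call it horizontal. The \emph{slope} of a chord or box at scale $s$ is its angle with the horizontal divided by $\theta_s$. For $\eta\le1$, a chord is \emph{$\eta$-level} if its slope lies in $[-\eta,\eta]$. Let $\pi_\eta(b,s)$ be the largest probability that a box at scale $s$ contains an $\eta$-level chord with $\Delta_s>b$.

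\begin{proposition}[One-step improvement]\label{boost}
Let model $1$ be flat, $\X\ge\X_1(r)$, $(C\X/\eta)^4\le H\le t_r^{1/100}$ and $|b|\le H$. Suppose that for all $s=2^{-i}r$ with $H-1\le i\le2H^{30}$,
\[
\sup_B\big\||\Delta_s|(B)\big\|_*\le\X\qquad\text{and}\qquad\pi_\eta(b,s)\le H^{-5000}.
\]
Then $\P(\Delta_r(B)>b+1/H)\le e^{-\sqrt H}$ for every box $B$ at scale $r$ with slope in $[-H,H]$.
\end{proposition}

Chords of $B$ are here oriented along the horizontal. The step can be iterated with $H,2H,4H,\dots$, at a total loss of $2/H$ in $b$. The next statement says that a bound on the mean of $\Delta$ is already a bound on $\Delta$.

\begin{proposition}[Rigidity]\label{rigid}
Consider two flat models with $z\lesssim1$, scales $r_n\to0$, horizontal directions $e_n$, and cut-offs tending to zero fast enough. Model $0$ may be replaced by a copy $D^{g_n}$ with $g_n$ within $O(1/t_{r_n})$ of an isometry. Suppose that, with $s=2^{-k}r_n$,
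\[
\sup_k\limsup_n\sup_B\big\||\Delta_s|(B)\big\|_*<\infty,\qquad\limsup_k\limsup_n\E\Delta_s(0,se_n)\le b .
\]
Then $\pi_1(b',2^{-k}r_n)\to0$ for all $k\ge0$ and $b'>b$.
\end{proposition}

\subsection{Geometric ingredient}
\begin{proposition}[Isotropy]\label{iso}
Every sequence of models is flat. As $r\to0$, it satisfies $z(r)\lesssim1$ and $\omega(r)/u_r\to0$.
\end{proposition}

To leading order, $\mu$ evolves across scales by affine curve shortening, which makes it round. To get beyond leading order we compare the model with a slightly sheared reflection of itself, in a cone of directions of opening $\pi/4$. By symmetry, a model and its reflection have the same mean on the boundary of this cone. The stochastic ingredients turn this equality of means into a pathwise boundary condition.

\section{Proof of the a priori ingredients}

A bar indicates that $\zeta$ is replaced by $-\zeta$. Submodularity of the perimeter gives
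\begin{equation}\label{super}
\G(M\cup N)+\G(M\cap N)\ge\G(M)+\G(N),\qquad \G(M\setminus N)+\bar\G(N\setminus M)\ge\G(M)+\bar\G(N).
\end{equation}
In particular $F$ is superadditive. Hence $f\in(0,\infty)$ exists, and $\E F(S)\le f|S|$ for lattice rectangles $S$.

Until Lemma~\ref{flat}, scales belong to $2^\Z\ell$. We use the following result of Ding and Wirth \cite[Theorem 1.6 and Section 2.4]{DW}. If $s\ge\ell$ and $P$ ranges over the unions of squares of $s\Z^2$ in $Q_{ns}$, then
\begin{equation}\label{dw}
\max_P\frac1{|\partial P|}\int_P\zeta\sim(\log n)^{3/4}\quad\text{with probability tending to one as }n\to\infty .
\end{equation}
They prove this for $\xi(P)$. For mollified noise, $\int_P\zeta-\xi(P)$ is a sum over the edges of $\partial P$ of Gaussians of variance $\lesssim s^2$. This changes the ratio by $O(\sqrt{\log n})$.

For an oriented edge of $s\Z^2$, let $\hat D$ be the infimum of $e$ over the simple curves that join its endpoints inside the square having the edge as a diagonal. These curves have $|w_\gamma|\le1$, so $\hat D$ is $s$-Lipschitz in $\xi$. By concatenation, $\hat\tau(s):=\E\hat D/s$ is non-increasing. The squares of different edges do not overlap. Replacing the edges of $\partial P$ by nearly optimal curves therefore gives sets $N$, equal to $P$ at distance more than $s/2$ from $\partial P$, with
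\begin{equation}\label{dress}
\sup_N\G(N)\ge\int_P\zeta-\sum_{\partial P}\hat D .
\end{equation}

\begin{lemma}\label{cut}
Let $\ell\le s\le L$. For (a) and (b) we do not assume $f=1$.
\begin{enumerate}
\item[(a)] Given a lattice-parallel $L\times O(s)$ rectangle, there is a set $N$ containing a neighborhood of it such that $\G(M\setminus N)\ge\G(M)-\mathcal K$ for all $M$. Here $\mathcal K$ depends only on the noise within distance $O(s)$, and $\E\mathcal K\lesssim(fs+\hat\tau(s)_+)L$.
\item[(b)] $0\le f-L^{-2}\E F(Q_L)\lesssim(fs+\hat\tau(s)_+)/L$.
\item[(c)] $L_\eps\to\infty$ as $\eps\to0$. If $f=1$, then $\hat\tau(s)\gtrsim t_s^{3/4}$ for $\ell\le s\le r_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Apply \eqref{dress} for $-\zeta$ to a slightly larger grid rectangle. By \eqref{super} the loss is at most $\bar F(S)-\bar\G(N)$, where $S\supset N$ is a rectangle of area $\lesssim sL$.

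(b) Cut $Q_{2L}$ into four squares by (a), and sum over dyadic $L$.

(c) First let $s=\ell=1$ and $L\sim\eps^{-3/2}$. The primitive $\int_0^{x_2}\zeta$ is $O(\sqrt{L\log L})\ll1/\eps$ on $Q_L$ with probability at least $1/2$, and then $F(Q_L)=0$. As $F(Q_L)$ is $L$-Lipschitz in $\xi$, we get $\E F(Q_L)\lesssim L$. So $f\to0$ by (b).

Now let $f=1$ and $n\sim s^{-1/2}$. With probability at least $1/2$, \eqref{dw} holds and all edges in $Q_{ns}$ have $\hat D\le s(\hat\tau(s)+C\sqrt{\log n})$. Then $F(Q_{2ns})\ge s(c\,t_s^{3/4}-\hat\tau(s))_+$ by \eqref{dress}. On the other hand $\E F(Q_{2ns})\lesssim s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{apriori}]
Let $\underline\Phi:=\min_{|v|=1}\Phi(v)$, so that $\Phi\le\sqrt2\,\underline\Phi\,|\cdot|$ by symmetry. Put $\hat\tau:=\underline\Phi$ below $\ell$. We choose $K$ large, then a dyadic $\delta$ small, and set $s_0:=\delta^{-3}\ell$.

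\step{Step 1 (The event)} In $B_{2L}$ we require $|\zeta|\le\delta^2\underline\Phi/s_0$. For $s_0\le s\le r$ we also require that the following be at most $\delta\hat\tau(s)s$:
\[
\Big|\int_T\zeta\Big|\ \text{ for }\operatorname{diam}T\le2Ks,\qquad|D(p,q)-\mu(q-p)|\ \text{ for }p,q\in\delta^2s\Z^2,\ |p-q|\le s .
\]
By concentration and Lemma~\ref{cut}(c), this fails with probability $\lesssim\sum_sL^2s^{-2}e^{-c\hat\tau(s)^2}\lesssim L^2e^{-c'\hat\tau(r)^2}$.

\step{Step 2 (Induction over scales)} Let $\lambda(s)$ be the minimum of $\underline\Phi$ and of all $\mu(v)/|v|$ with $v\in\delta^2s'\Z^2$, $s'/4\le|v|\le s'$, $s_0\le s'\le s$. We claim the following in $B_{2L-100Ks}$, with $C$ independent of $K$ and $\delta$.
\begin{enumerate}
\item[(I)] For $|x-y|\le s$, the energy has minimizers among curves of diameter at most $Ks$. Their diameter and $\|w_\gamma\|_2$ are at most $C|x-y|$, so the minimum is $D(x,y)$.
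\item[(II)] $(1-C\delta)\lambda(s)|x-y|\le D(x,y)\le C\lambda(s)s$.
\item[(III)] $\lambda(s)\ge0.99\lambda(s/2)$ and $\hat\tau(s)\le C\lambda(s)$.
\end{enumerate}
For $s<s_0$ this is clear, since $e(\gamma)=(1+O(\delta))\int\Phi(\dot\gamma)$. Assume it below $s$. Cut a curve of diameter at most $Ks$ at its successive exits from balls of radius $s/4$. In \eqref{concat} there is one triangle for each complete piece, and $\hat\tau(s)\le C\lambda(s/2)$. Hence
\begin{equation}\label{chop}
e(\gamma)\ge(1-C\delta)\sum e(\gamma_j)\ge0.999\,\lambda(s/2)\sum|x_{j+1}-x_j| .
\end{equation}
In particular, curves of diameter $s'\le s$ have energy $\gtrsim\lambda(s')s'$.

For the upper bound in (II), take $v$ attaining $\lambda(s/4)$. Start at a grid point near $x$. Go along two straight lines, by geodesic steps $\pm v$ and $\pm v^\perp$, to within $s/4$ of $y$. Closing the two gaps by (II) at scale $s/4$ uses less than $0.6$ of the claimed bound, so the constant does not grow. Together with \eqref{chop} this bounds the diameter of minimizing sequences. Iterating \eqref{chop} down to $s_0$ bounds their length. So minimizers exist, are simple, and have minimizing subarcs.

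The iteration also shows that a minimizer is covered by $C(|x-y|/s')^{3/2}$ balls of radius $s'$. Its arc between the first and last visit to such a ball has energy $\lesssim\lambda(s')s'$, so it consists of $O(1)$ arcs of diameter $s'/10$. Thus $|w_\gamma|\lesssim\log(C|x-y|/\operatorname{dist}(\cdot,\gamma))$ on its support, which proves (I). If $\gamma$ stays within $h$ of its chord, cut it at scale $h$. The same observation shows that there are $O(|x-y|/h)$ pieces, with bounded overlap, and that $w_p$ is bounded. Hence $\|w_\gamma\|_2^2\lesssim|x-y|h$.

The first part of (III) follows from \eqref{chop} and Step 1. For the second, join by geodesics the points of a fine Whitney decomposition of an edge, stopped at scale $s_0$, and erase loops. This gives $\hat D\le C\lambda(s)s$ on an event of probability at least $1/2$ (take $L=1$), and concentration does the rest. For the lower bound in (II), move $x$ and $y$ to grid points. By (II), (III) and \eqref{concat} this costs at most $C\delta\lambda(s)s$. The induction is complete.

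Since $D\le\hat D$, we have $\lambda\sim\hat\tau$. Summing the areas of the fans in the iteration of \eqref{chop} gives $\|w_\gamma\|_1\lesssim s\,e(\gamma)/\hat\tau(s)$ for curves of diameter $s$.

\step{Step 3 (Sets, and the size of $\hat\tau$)} Cut each loop of $\partial M$ at its exits from balls of radius $2s$, and merge the last two arcs if necessary. Deform the inscribed polygons onto $s\Z^2$, using $O(1)$ triangles per edge. This gives an integer-valued $w$, constant on grid squares, with
\begin{equation}\label{coarse}
\G(M)\le\int w\zeta-\frac\Sigma2,\qquad\int|\nabla w|+\frac1s\|w-1_M\|_1\lesssim\frac\Sigma{\hat\tau(s)} .
\end{equation}
Suppose $\hat\tau(s)\gg t_s^{3/4}$ and take $L\sim\hat\tau(s)^2$. By \eqref{coarse}, \eqref{dw} and the coarea formula, $F(Q_L)=0$ with probability at least $1/2$. Thus $\E F(Q_L)\lesssim L$, and Lemma~\ref{cut}(b) contradicts $f=1$. So $\hat\tau(s)\sim t_s^{3/4}$, which proves (a) and (b). For $s=\ell$ it gives $\log L_\eps\sim\eps^{-4/3}$.

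\step{Step 4} We add to the event that (c) holds for triangles, and for pairs in a grid of mesh $\sim st_s^{-2}$. This costs the stated probability. By (b) and \eqref{concat}, (c) extends to all pairs. Finally (d) follows from \eqref{coarse} and $\int w\zeta\lesssim t^{9/16}\|w\|_1/s$.
\end{proof}

Taking expectations in \eqref{concat}, we see that $\mu$ is subadditive. Therefore $\tau(r/n)\ge\tau(r)\sim t_r^{3/4}$ for integers $n$, and $|\mu(v+h)-\mu(v)|\lesssim t_{|h|}^{3/4}|h|$.

\begin{lemma}[Flatness]\label{flat}
Let $\alpha=\alpha(r)$ be small and $|x-y|\le r$.
\begin{enumerate}
\item[(a)] $\big|D(x,y)-\tau(r)|x-y|\big|\lesssim\alpha t^{3/4}r$.
\item[(b)] On a geodesic from $x$ to $y$, a sub-chord of length $2^{-i}|x-y|$ makes an angle $\lesssim\sqrt\alpha\,(1+i)$ with $y-x$.
\item[(c)] Let $r'<r$ and let $y-x$ lie in a cone $J$ whose opening is at most $\pi/4$ and much larger than $\sqrt\alpha\log(1/\eta)$. Then the geodesic has a subdivision into sub-chords pointing into $J$, each of which is within an angle $\eta$ of $\partial J$ or shorter than $r'$. If $|x-y|\ge r'$, all have length $\gtrsim\eta r'$.
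\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $\phi(s):=\mu(se_1)-\tau(r)s$. Cut a geodesic from $0$ to $y=(s+s')e_1$ at its first exit $p$ from $B_s(0)$ and its last entrance $q$ into $B_{s'}(y)$. The middle arc has non-negative energy, so
\begin{equation}\label{split}
D(0,y)\ge D(0,p)+D(q,y)-\text{two triangles}.
\end{equation}
With subadditivity this gives $|\phi(s+s')-\phi(s)-\phi(s')|\le E:=C(\omega(r)+t^{9/16}r)$. Use this with $s'=s$ for $s\le r/2$, and with $s'=r-s$ otherwise. As $\phi(r)=0$, we find $|\phi|\le3E$ on $[0,r]$.

(b) By (a) at scale $C|x-y|$, every point $p$ of the geodesic has $|x-p|+|p-y|\le(1+C\alpha)|x-y|$. Iterate this along nested sub-chords.

(c) If a chord is of neither type, take the linear form that vanishes on the nearer edge of $J$. Split the arc at a point where this form takes the mean of its values at the endpoints. Both new chords have relative length $\gtrsim\eta$, and by (b) they point into $J$. Repeat.
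\end{proof}

\section{Proof of the stochastic ingredients}

In this section the models whose geodesics we follow are flat, and $\X\ge\X(r)$.

\subsection{Regular boxes}
Let $B$ be a box at scale $r$. In \emph{rescaled coordinates} we measure lengths along $B$ in units of $r$, and across $B$ in units of $r\theta$. Note that $r^2\theta=u^2$ and $\tau r\theta^2\sim u$. Let $\Lambda B$ be the concentric parallel rectangle with sides $16r$ and $r\min(\Lambda\theta,1)$, and let $\frac12\Lambda B$ be its homothetic half. For dyadic $\Lambda\ge C\X$, we call $B$ \emph{$\Lambda$-regular} if
\begin{itemize}
\item $Z_{2^{-i}r}\le\Lambda(1+|i|)$ for all chords at scale $2^{-i}r$ in $\Lambda B$, for $-5\le i\le\sqrt t$;
\item $|\int_T\zeta|\le\Lambda^{2/3}u\sqrt{a\log(2+1/a)}$ for all triangles $T\subset\Lambda B$ of rescaled area $a$.
\end{itemize}
The chords at depth $i$ are covered by $(2^{|i|}\Lambda)^C$ boxes. By a union bound and Dudley's bound, regularity fails with probability at most $\Lambda^C\exp(-c(\Lambda/\X)^{10/9})$. Let $Y(B)$ be the least $\Lambda$ for which $B$ is regular. It is local, and $\|Y(B)\|_*\lesssim\X\log\X$.

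\begin{lemma}\label{reg}
Let $B$ be $\Lambda$-regular and $X(x,y):=(D(x,y)-\tau(r)|x-y|)/u$.
\begin{enumerate}
\item[(a)] $|X(x,y)|\lesssim\Lambda(|x-y|/r)^{1/2}$ in $\Lambda B$.
\item[(b)] The geodesic of a chord in $\frac12\Lambda B$ at scale $s=2^{-i}r$, $i\le\sqrt t$, stays within $C\sqrt{\Lambda(1+|i|)}\,s\theta$ of it. For a chord of $B$, the sub-chords at scale $2^{-i}r$ thus make an angle $\lesssim\sqrt\Lambda(1+i)^{3/2}\theta$ with it. A geodesic that has a chord of $B$ as a sub-chord stays in $\frac12\Lambda B$ up to distance $2r$ from this chord.
\item[(c)] If $x,y\in\frac12\Lambda B$ are moved by at most $h\le1$ in rescaled coordinates, then $X(x,y)$ changes by $\lesssim\Lambda^2h^{1/10}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Taking the mean of $Z_s$ shows $|\tau(s/2)-\tau(s)|\lesssim\X t^{-1/4}$, which gives (a). Below depth $\sqrt t$ use Proposition~\ref{apriori}.

(b) Let $p\in\Lambda B$ be a point of the geodesic at distance $ks\theta$ from its chord. The detour through $p$ costs $ck^2u_s$. By \eqref{concat} and regularity,
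\[
k^2\lesssim\Lambda(1+|i|)+\Lambda^{2/3}\sqrt{(1+k)(1+|i|)}.
\]
This is the claim. Applied at a first exit point, it also shows that the geodesic does not leave $\Lambda B$. The last statement follows from the same bound for three successive points.

(c) It suffices to move $y$ to $y'$. By (a) we may assume $|x-y|\ge2h^{1/5}r$. Let $p$ be a point of the geodesic at distance $h^{1/5}r$ from $y$. Then
\[
D(x,y')-D(x,y)\le D(p,y')-D(p,y)+\text{two triangles of rescaled area}\lesssim\Lambda h .
\]
By (a), the $X$-terms on the right are $\lesssim\Lambda h^{1/10}$. The directions from $p$ and from $x$ to $y$ make angles $\lesssim\Lambda\theta h^{-1/5}$ with $B$. So $|p-y'|-|p-y|$ and $|x-y'|-|x-y|$ differ by $\lesssim\Lambda^2h^{3/5}r\theta^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{fluct}]
The gradient of $D(x,y)$ with respect to $\xi$ is $-\Pi w_\gamma$ for a minimizer $\gamma$. For a chord at scale $s$ its norm is always $\lesssim t_s^{1/4}u_s$. On $G$ it is $\lesssim Y^{1/4}u_s$, by Proposition~\ref{apriori}(b) and Lemma~\ref{reg}(b). The Gaussian inequality $\|D-\E D\|_p\lesssim\sqrt p\,\big\||\nabla D|\big\|_p$ of \cite{Pi} gives
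\[
\|D(x,y)-\mu(y-x)\|_p\lesssim p^{3/4}\X^{1/3}u_r\qquad\text{for }|x-y|\le16r .
\]
Let $V_\Lambda$ be the maximum of $|D-\mu|/u$ over a net of rescaled mesh $\Lambda^{-30}$ in $\frac12\Lambda B$. By a union bound, $V:=\sup_\Lambda V_\Lambda/\log\Lambda$ has $\|V\|_p\lesssim p^{3/4}\X^{1/3}$. If $B$ is $\Lambda$-regular, $X$ varies by $O(1)$ between net points, by Lemma~\ref{reg}(c). So does $\E X$, by the same bound for the least regular $\Lambda'\ge\Lambda$. Hence on $G$
\[
\sup_{\frac12YB}|D-\mu|/u\lesssim1+V\log Y,
\]
and the right-hand side has $\|\cdot\|_*\lesssim\X^{1/2}$.

Now repeat the proof of Lemma~\ref{flat}(a), taking expectations in \eqref{split}. The points $p,q$ lie in $\frac12YB$, and the triangles have rescaled area $\lesssim\sqrt Y$. They contribute $u\,\E Y^{11/12}$. So we may take $E\lesssim\omega(r)+\X^{19/20}u$, which gives the bound on $z(r)$.
\end{proof}

\subsection{Sums along geodesics}
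At each scale $s$ fix a family $\mathcal B$ of boxes, using a grid of directions and a grid of positions for each direction. We arrange that every chord lies in a box of $\mathcal B$, and that only $O(\Lambda^2)$ boxes of $\mathcal B$ contain a chord of a given $\Lambda B$.

\begin{lemma}\label{greedy}
Let $V\ge0$ be a local function of chords at scale $s$. Let $B_0$ be a box at scale $Ns$ with $N\ge C$, put $N_*:=\min(N,t_s^{100})$, and let $\X\ge\X(N_*s)$. Consider all subdivisions of geodesics of chords of $B_0$. If $N>N_*$, require that their pieces point into a common cone of opening $\pi/2$. Sum $V$ over the pieces at scale $s$. On $G$, outside an event of probability $e^{-\sqrt{N_*}}$, the following holds for all these subdivisions.
\begin{enumerate}
\item[(a)] If $\E e^{V(B)}\le2$ for all $B$, then $\sum V\lesssim N\log\X$.
\item[(b)] If $V\in\{0,1\}$ and $\P(V(B)=1)\le n^{-10}$ for all $B$, where $C\le n\le\sqrt{N_*}$, then $\sum V\lesssim\X^3N/n$.
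\end{enumerate}
If $N\ge t_s^3$, this holds simultaneously for all $B_0$ in a fixed bounded set.
\end{lemma}

\begin{proof}
Let $N=N_*$. By Lemma~\ref{flat}(b) the geodesic advances along $B_0$. Cut it into $O(N)$ chords at scale $s$, lying in boxes $B_1,B_2,\ldots\in\mathcal B$. By Lemma~\ref{reg}(b), $B_{j+1}$ is one of $O(Y(B_j)^2)$ boxes determined by $B_j$.

Let $V'\ge0$ be a local function of boxes with $\E e^{V'}\le\X^C$. For a deterministic advancing sequence $(B_j)$, the variables with distant indices are independent. So H\"older's inequality gives, for small $c$,
\[
\E\prod_je^{cV'(B_j)}1_{Y(B_j)=\Lambda_j}\le\prod_j\X^C\,\P(Y(B_j)=\Lambda_j)^c .
\]
Summing over $\Lambda_j$ and $B_{j+1}$ costs a factor $\X^C$ per step. Hence, for given $B_1$, we have $\sum V'(B_j)\lesssim N\log\X$ outside probability $\X^{-CN}$, with $C$ as large as we wish. Outside probability $e^{-2N}$ we have $Y(B_0)\lesssim\X^2N$, which leaves $(\X N)^C$ choices for $B_1$. In a bounded set there are at most $s^{-3}$ choices.

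For (a) take $V'(B):=\frac12V(Y(B)B)$. Every piece lies in some $Y(B_j)B_j$, with $O(1)$ pieces for each $j$.

For (b) use the argument at scale $ns$. Divide $nB$ into $16n$ slabs of length $s$. Count the slabs in which a chord of $nB$ with $V=1$ starts. Each is counted with probability at most $1/n$, and distant slabs are independent. Let $V'(B)$ be this number plus $Y(B)$, divided by $C\X^2$. The $j$-th arc contains $\lesssim\X^2V'(B_j)$ starting points of pieces with $V=1$; this is trivial if $Y(B_j)>n$. The failure probability is now $e^{-N/n}$.

If $N>N_*$, group the pieces into $O(N/N_*)$ arcs at scale $N_*s$, according to their projection onto the axis of the cone. Then use the simultaneous statement.
\end{proof}

\subsection{Geodesics return to every direction}
\begin{lemma}\label{decay}
For $C\X^{10}\le n\le\sqrt t$ we have $\tau(2^{-n}r)-\tau(r)\gtrsim nt^{-1/4}$.
\end{lemma}

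\begin{proof}
Let $N=2^n$, and let $h$ range over the functions on $[0,N]$ that vanish at both ends and are affine between integers. Let $W(h)$ be the white noise integral over the signed subgraph. By \cite[Theorem 1]{OP} and scaling, for each $a>0$,
\[
\frac1N\max_h\Big(W(h)-a\int h'^2\Big)=c\,a^{-1/3}n+O(1)\qquad\text{in }L^1(\P),\ \text{with }c>0 .
\]
Comparing $a$ with $a/2$ shows that the maximizer has $\int h'^2\lesssim Nn$ with high probability. Draw its graph in the rescaled coordinates of $s=2^{-n}r$, cut it into chords at scale $s$, and replace these by geodesics. The polygon has length at most $s(N+\theta_s^2\int h'^2)$. All chords lie in a deterministic family of $N^C$ boxes, so $Z_s\lesssim\X n^{9/10}\le\theta_s^{-2}$ on them with high probability. For $a$ large we obtain, with probability at least $1/2$,
\[
D(0,re_1)\le\tau(s)r+u_sN(C\X n^{9/10}-cn).
\]
With probability at least $3/4$, the left-hand side is at least $\tau(r)r-C\X u_r$.
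\end{proof}

\begin{lemma}\label{return}
Let $(C\X/\eta)^4\le H\le t^{1/100}$, and let $B$ be a box at scale $r$ with slope in $[-H,H]$. At each scale $2^{-i}r$ with $H-1\le i\le2H^{30}$, let $V\ge0$ be local with $\|V(\cdot)\|_*\le\X$ on boxes. Let a local rule declare some chords bad, with probability at most $H^{-5000}$ per box. Then, outside probability $e^{-\sqrt H}$, every geodesic of a chord of $B$ has a subdivision into pieces at these scales such that:
\begin{itemize}
\item all pieces have slope $O(H^8)$;
\item the pieces that are bad or not $\eta$-level satisfy $\sum(H+V)\cdot\text{length}\le H^{-4}r$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $A=\operatorname{diag}(1/2,2)$. For nearly horizontal chords $v=y-x$ put $Z'_s:=\big|D^A-\tau(s)|Av|\big|/u_s$, truncated as before. It has $\|\cdot\|_*\lesssim\X$ on boxes. We also call a chord bad if $V$, $Z$, $Z'$ or the variable $Y$ of its box in $\mathcal B$ exceeds $H$. We may assume that $Z,Z',Y\le H$ for $B$.

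Cut the geodesic into $2^H$ pieces of equal horizontal extent. By Lemma~\ref{reg}(b) their slopes are $O(H^2)$. Split each piece at a point of mean height, and continue until every piece is
\[
\text{(1) bad},\quad\text{(2) $\eta$-level},\quad\text{(3) of slope beyond $\pm H^8$},\quad\text{or (4) shorter than }2^{-H^{30}}r .
\]
A piece is assigned to the first type that applies. Consider a piece that is split, and a part of it of relative length $2^{-i}$. Its slope is at most $H^8+C\sqrt H(1+i)^{3/2}$ in size, and its relative height is $\gtrsim\eta$. Thus $i\lesssim\log H$, and all slopes stay below $2H^8$ in size.

\textit{Type (1).} Apply Lemma~\ref{greedy}(b) with $n=H^{400}$, and Lemma~\ref{greedy}(a) to $c((V+Z+Z')/\X)^{10/9}$. By H\"older's inequality and a sum over the scales,
\[
\sum_{(1)}(H+V+Z+Z')\cdot\text{length}\lesssim H^{30}\X^2H^{-40}r\le H^{-9}r .
\]

\textit{Type (3).} Splitting preserves the sum of the absolute heights. So these pieces have total length $\lesssim H^{2-8}r$.

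\textit{Type (4).} Apply \eqref{sub} to $D^A-D$. For a piece at scale $s$ of horizontal extent $l$,
\[
D^A-D=-\tfrac12\tau(s)\,l+O\big((H^{16}+Z+Z')u_s\big).
\]
It follows that $\sum_j(\tau(s_j)-\tau(r))\,l_j\lesssim H^{16}u_r$. All terms are non-negative. By Lemma~\ref{decay}, the pieces of type (4) have total length $\lesssim H^{-14}r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{boost}]
Use Lemma~\ref{return} for model $1$ with $V=|\Delta|$, declaring the $\eta$-level chords with $\Delta>b$ bad. By \eqref{sub}, $\Delta_r$ is at most a weighted sum of the values of $\Delta$ on the pieces. The weights are comparable to the relative lengths and sum to $1+O(H^{30}/t)$. So $\Delta_r\le b+O(H^{-4})$.
\end{proof}

\subsection{Proof of Proposition~\ref{rigid}}
Here $o(1)$ refers to $n\to\infty$, in probability, and ``level'' means $1$-level. Lemma~\ref{reg} also applies to the copy $D^{g_n}$, because $\tau(|g_nv|-|v|)/u$ is bounded and Lipschitz in rescaled coordinates. Put
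\[
b_k:=\inf\{b':\pi_1(b',2^{-k}r_n)\to0\},\qquad b^*:=\limsup_kb_k .
\]
Iterating Proposition~\ref{boost} any finite number of times gives, for large $H$:
\begin{itemize}
\item[$(*)$] If $|b'|\le H/2$ and $\limsup_n\pi_1(b',2^{-k}r_n)<H^{-5000}$ for all large $k$, then $\Delta\le b'+2/H+o(1)$ on every box of bounded slope, at every scale $2^{-k}r_n$.
\end{itemize}
In particular $b^*$ is finite and $b_k\le b^*$ for all $k$. The defect
\[
\U(x,y):=b^*t^{-1/4}(y_1-x_1)-(D_0-D_1)(x,y)
\]
is non-negative up to $o(u)$ on chords of bounded slope. By \eqref{sub} it is superadditive along geodesics of model $1$. Assume that $\beta:=(b^*-b)/2>0$. We shall lower $b^*$, which is a contradiction. Constants may now depend on $\beta$.

\step{Step 1 (Gates)} Fix a large $H$ and a dyadic $\Lambda\sim(\log H)^2$. Put $h:=\Lambda^{-40}$ and $\Gamma:=\Lambda^2$. Let $r=2^{-k}r_n$ with $k$ large, and work in the rescaled horizontal coordinates of a scale $s=2^{-i}r$. A \emph{gate} is a pair $g=(p,q)$ with $p\in\Lambda^{-1}\Z\times\Z$ and $q=p+(\Lambda^{-1},0)$. It carries the potential
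\[
V_g:=V_p+V_q,\qquad V_p(x):=\Gamma\,\chi_1(x_1-p_1)\,\chi_2(x_2-p_2).
\]
Here $\chi_1$ is a smooth probability density on $[-h^3,h^3]$, and $0\le\chi_2\le1$ is a cut-off for $[-h/2,h/2]$ in $[-h,h]$. Let $\varphi_g:=-\partial_2V_g/u_s$, so that $\|\varphi_g\|_{L^2(\R^2)}\le\Lambda^C$. By Green's formula, replacing $\xi$ by $\xi+\varphi_g$ lowers $e(\gamma)/u_s$ by the \emph{reward} $\int_\gamma V_g\,dx_1$. This holds up to a term that depends only on the endpoints and is the same for both models.

By Lemma~\ref{flat}(b) and Proposition~\ref{apriori}(a), geodesics are graphs up to $o(1)$, both uniformly and in the $L^1$-norm of winding numbers. By the Cameron--Martin theorem this remains true for $\xi+\varphi_g$. So a geodesic collects a reward between $-o(1)$ and $\Gamma+o(1)$ from each of $V_p$ and $V_q$.

Call a level chord at scale $s$ good if its box is $\Lambda$-regular for both models, and if over its middle third, within height $2$, there is a gate with
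\begin{equation}\label{gate}
\U(p,q)\ge\frac{\beta u_s}{2\Lambda},\qquad|\xi(\varphi_g)|\le\Lambda\|\varphi_g\|_2 .
\end{equation}
The variable $\Lambda\U(p,q)/u_s$ has mean at least $\beta$ and bounded variance. So the first condition has probability at least $c$, independently for $c\Lambda$ separated gates. Hence a box contains a level chord that is not good with probability at most $H^{-5000}$.

Fix a chord $(x,y)$ at scale $r$ with slope in $[-2,2]$. Consider the finitely many gates within distance $2Hr\theta$ of it, at the scales of Lemma~\ref{return}. Let $E_g$ be the event that $g$ satisfies \eqref{gate} for a good sub-chord of some geodesic of model $1$ from $x$ to $y$. By Lemma~\ref{return},
\begin{equation}\label{many}
\sum_gs_g1_{E_g}\ge r/4\qquad\text{outside probability }e^{-\sqrt H},
\end{equation}
where $s_g$ is the scale of $g$.

\step{Step 2 (Forcing)} On $E_g$, reroute the good sub-chord by geodesics through the four points $p\pm(h^3,0)$ and $q\pm(h^3,0)$. By Lemma~\ref{reg} this costs $O(\Lambda u_s)$ and collects the reward $2\Gamma-o(1)$. Hence every geodesic of model $1$ for $\xi+\varphi_g$ collects at least $2\Gamma-O(\Lambda)$, and so at least $3\Gamma/4$ from each of $V_p$ and $V_q$.

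Let $p'$ be its last point in the support of $V_p$, and $q'$ its next point in the support of $V_q$. The arc between them collects no reward. The old geodesic of model $0$ from $p'$ to $q'$ collects at least $-o(1)$. So the shift does not decrease $\U(p',q')$ by more than $o(u_s)$. By \eqref{gate} and Lemma~\ref{reg}(c),
\begin{equation}\label{forced}
\U(p',q')[\xi+\varphi_g]\ge\beta u_s/(4\Lambda).
\end{equation}
Moreover the shift changes $\U(x,y)$ by at most $\delta u_r$, where $\delta:=C\Gamma2^{-H}$.

\step{Step 3 (Counting)} Call $g$ \emph{marked} if $\xi-\varphi_g\in E_g$. Two gates with the same scale and the same $p_1$ cannot both be marked, since a graph collects at most $\Gamma$ from their two potentials $V_p$ together. At a fixed scale, apply \eqref{forced} and superadditivity to every third marked gate. Summing over the scales gives
\[
\sum_{g\text{ marked}}s_g/r\lesssim\Lambda H^{30}\,\U(x,y)/u_r+o(1).
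\]
On $E_g$, the Cameron--Martin density of the shift is at least $e^{-\Lambda^C}$, by \eqref{gate}. Let $P(\lambda):=\limsup_n\P(\U(x,y)\le\lambda u_r)$. Then \eqref{many} yields
\begin{align*}
P(\lambda)-e^{-\sqrt H}&\le4\limsup_n\sum_g\frac{s_g}r\,\P\big(E_g,\ \U(x,y)\le\lambda u_r\big)\\
&\le4e^{\Lambda^C}\limsup_n\E\Big[\sum_{g\text{ marked}}\frac{s_g}r;\ \U(x,y)\le(\lambda+\delta)u_r\Big]
\le\frac{\lambda+\delta}{4\nu}\,P(\lambda+\delta),
\end{align*}
where $\nu:=e^{-\Lambda^{C'}}$. The last factor in front of $P$ is at most $1/2$ while $\lambda+\delta\le2\nu$, and $\nu/\delta\ge H$. Iterating, we get $P(\nu)\le3e^{-\sqrt H}$.

\step{Step 4 (Conclusion)} Take a union bound over a net of rescaled mesh $(\nu/H)^{30}$, and use Lemma~\ref{reg}(c) with $Y\le H$. Since $\log(1/\nu)$ is a power of $\log H$, we find for all large $k$
\[
\limsup_n\pi_1(b^*-\nu/4,2^{-k}r_n)\le e^{-\sqrt H/2}<(16/\nu)^{-5000}.
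\]
Now $(*)$, with $16/\nu$ in place of $H$, gives $b^*\le b^*-\nu/8$. Therefore $b^*\le b$. \qed

\section{Proof of the geometric ingredient}

We prove Proposition~\ref{iso} in four steps.

\step{Step 1 ($\alpha\to0$)} Let $T_n\to\infty$ and let the cut-offs tend to zero fast enough. Put
\[
\phi_n(t,v):=T_n^{-3/4}e^{tT_n}\mu(e^{-tT_n}v)\sim t^{3/4}|v|,\qquad t>0 .
\]
By subadditivity these functions are asymptotically Lipschitz in $v$ and non-decreasing in $t$. Along a subsequence they converge to a limit $\phi$ at its continuity times, where $\phi(t,\cdot)$ is a norm. It suffices to show that $\phi$ is continuous and Euclidean, since the convergence is then locally uniform. We view $\phi(t,\cdot)$ as a support function, and write $\vartheta$ for the angle.

A model with Euclidean $\Phi$ and radial $\rho$ has $\omega=0$, so it is flat. Along a further subsequence its limit is $\varrho(t)|v|$. Its dilations by $e^{t_0T_n}$ and their affine copies give, after adding a linear form, the shrinking ellipses
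\[
\chi(t,v)=\varrho(t+t_0)|Av|+a\cdot v,\qquad\det A=1 .
\]
Linear forms are additive along curves, so they do not affect \eqref{sub}. We obtain two comparison principles for $t'<t$.
\begin{enumerate}
\item[(A)] If $\chi<\phi$ on the unit circle at time $t$, then $\chi\le\phi$ at time $t'$. To see this, cut a geodesic of our model at scale $e^{-tT_n}$, and use \eqref{sub} and Proposition~\ref{apriori}(c).
\item[(B)] Let $J$ be a short arc. If $\phi<\chi$ on $\{t\}\times J$ and on $[t',t]\times\partial J$, then $\phi\le\chi$ on $\{t'\}\times J$. Here subdivide a geodesic of the elliptic model by Lemma~\ref{flat}(c).
\end{enumerate}
By (A) with small discs, $\phi$ is continuous and $\varrho$ is locally Lipschitz. This provides the uniform convergence used in (B).

Writing $\mathcal R\chi:=\chi+\partial_\vartheta^2\chi$, one computes $\partial_t\chi=\varrho'\varrho^{1/3}(\mathcal R\chi)^{-1/3}$. By (B) and a small change of $a$, no $\chi$ can equal $\phi$ at a point $(t',\vartheta')$ and exceed it elsewhere in a neighborhood within $\{t\ge t'\}$. Apply this to $\phi=\varrho$ at one point of differentiability, with an ellipse built from another such point and with $\mathcal R\chi$ slightly larger than $\varrho(t')$. It follows that $\varrho'\varrho^{1/3}$ is almost everywhere a constant $\mathsf a>0$. So the ellipses solve
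\begin{equation}\label{acsf}
\partial_t\psi=\mathsf a\,(\mathcal R\psi)^{-1/3},
\end{equation}
which is affine curve shortening as $t$ decreases.

Let $\psi$ be a smooth, strictly convex solution with a constant slightly smaller than $\mathsf a$. Then $\phi<\psi$ is preserved as $t$ decreases. Indeed, at a first contact, a tangent ellipse with $\mathcal R\chi$ slightly larger than $\mathcal R\psi$ would touch $\phi$ in the way just excluded. If the constant is slightly larger than $\mathsf a$, then $\psi<\phi$ is preserved. Here, at a first contact, inscribe a small tangent ellipse with $\mathcal R\chi$ slightly smaller than $\mathcal R\psi$. It has $\chi<\psi$ in all directions at slightly larger $t$. After a small translation this contradicts (A).

Every convex body is the initial value, in Hausdorff distance, of a smooth strictly convex solution that shrinks to a point \cite[Section 6]{An}. Comparing with dilates of such solutions, we see that $\phi$ is itself a smooth solution of \eqref{acsf} on $(0,\infty)$. Compact convex ancient solutions are shrinking ellipses \cite{Ch}. By the symmetry of $\mu$, they are circles here.

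\step{Step 2 (Reflection, and flatness)} Let $S$ be the reflection in a line of angle $\vartheta_0$. On the rays of angle $\vartheta_0+j\pi/4$, it acts as a multiple of the quarter turn. So $\mu(Sv)=\mu(v)$ on these rays. Let $J$ be the cone between two adjacent ones. Let $A$ contract by $e^{-\kappa}$ along the bisector of $J$ and expand by $e^\kappa$ across it. If $\sqrt\alpha\log(1/\kappa)\ll1$ and $t^{-2}\le\kappa\ll1$, then
\begin{equation}\label{margin}
\mu(Sv)-\mu(SAv)\sim\kappa\,t_{|v|}^{3/4}|v|\qquad\text{for }v\in J .
\end{equation}
The upper bound is subadditivity. For the lower bound put $y=Sv$ and $y'=SAv$. The vector $y-y'$ makes an angle at most $\pi/4+O(\kappa)$ with $y$. Let $p$ be a point of the geodesic from $0$ to $y$ at distance $100|y-y'|$ from $y$. By Lemma~\ref{flat}, $D(p,y')-D(p,y)\le-ct^{3/4}|y-y'|$. Reroute at $p$. The triangle $pyy'$ is negligible and the triangle $0yy'$ has mean zero. This proves \eqref{margin}.

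We now take $D_0=D^{SA}$ and $D_1=D$. Suppose we know $\mu(SAv)\le\mu(v)+E$ for all $S$, $J$ and $v\in J$ with $r/t^2\le|v|\le r$. Any two vectors of equal length are related by a reflection, so \eqref{margin} gives
\begin{equation}\label{goal}
\omega(r)\lesssim\kappa\,t^{3/4}r+E+r/t .
\end{equation}

First choose $\eta=\alpha(r)^2$ and $\kappa=C_1(\eta+t_r^{-3/16})$ with $C_1$ large. Subdivide by Lemma~\ref{flat}(c), with $r'$ so small that $\alpha(r')\ll\kappa$; this is possible by Step 1. By \eqref{margin} and Proposition~\ref{apriori}(c), both types of pieces have $D_0\le D_1$. So \eqref{goal} holds with $E=0$, at $r$ and at all smaller scales. That is,
\[
\alpha(r/K)\lesssim\alpha(r)^2+t_r^{-3/16}.
\]
Since $\alpha\to0$, the model is flat.

\step{Step 3 ($z\lesssim1$)} We next let $\kappa\gtrsim1/t_r$ be smaller. By flatness, all chords in $J$ have $D_0\le D_1$ below the scale $r'$ given by $t_{r'}=C\kappa^{-16/3}\le t_r^6$. Take either edge of $J$ as the horizontal. We claim that \eqref{goal} holds with $E=r/t$, provided that
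\begin{equation}\label{bc}
\pi_\eta(0,s)\le t_s^{-1000}\quad\text{for }r'\le s\le r,\text{ with some }\eta=\eta(s)\ge t_s^{-40}.
\end{equation}
Indeed, subdivide by Lemma~\ref{flat}(c) with angular tolerance $t_r^{-C}$. The only pieces with $D_0>D_1$ are then $\eta$-level chords with $\Delta>0$. By a union bound there are none at scales $s\ge rt_s^{-100}$, outside probability $t_r^{-10}$. At each smaller scale, Lemma~\ref{greedy}(b) with $n=t_s^{10}$ bounds their total length by $Crt_s^{-7}$. They contribute $\lesssim t_s^{3/4}$ per unit length to \eqref{sub}. Summing over the scales and taking expectations proves the claim.

Choose $\kappa=C_1\X(r)^{2/3}/t_r$. For $s\le r$ put $\X:=\X(r)t_s/t_r$ and $\eta:=\X^{-30}$. Then $C_1\X^{2/3}\le\kappa t_s\le C_1\X$. At the scales in $[s^2,s]$ we have $\|\Delta\|_*\lesssim C_1\X$ on boxes. On $\eta$-level chords, $|\mu(Sv)-\mu(v)|\lesssim u$, by the mean of Lemma~\ref{reg}(c). Let $H:=(C_1\X)^{200}$. By \eqref{margin} and Proposition~\ref{fluct}, outside probability $H^{-10^5}$ all $\eta$-level chords in a box satisfy
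\[
\Delta\le-c\kappa t_s+C\X^{1/2}\log H\le-1,
\]
if $C_1$ is large. If $H>t_s^{1/100}$, this is \eqref{bc}. Otherwise iterate Proposition~\ref{boost} until $H$ reaches $t_s^{1/100}$. This uses fewer than $\sqrt{t_s}$ scales and again gives \eqref{bc}.

By \eqref{goal}, $\omega(r)/u_r\lesssim\X(r)^{2/3}$. So $z(r)\lesssim\X(r)^{19/20}$ by Proposition~\ref{fluct}, and hence $\X(r/K)\lesssim\X(r)^{19/20}$. Therefore $\X$ and $z$ are bounded.

\step{Step 4 ($\omega/u\to0$)} Fix $\epsilon>0$ and choose $\kappa=\epsilon/t_r$. At scales where $\kappa t_s$ exceeds a large constant, \eqref{bc} follows as in Step 3, with $\eta=1$ and $H=(\kappa t_s)^{200}$. At the remaining scales, $SA$ is within $O(1/t_s)$ of an isometry. There $\Delta$ has mean at most $-c\epsilon$ on horizontal chords, by \eqref{margin}. Proposition~\ref{rigid} applies along any sequence of such scales and of reflections. So $\pi_1(-c\epsilon/2,s)\to0$ uniformly as $r\to0$. Iterating Proposition~\ref{boost} from a large fixed $H$ gives \eqref{bc}. By \eqref{goal}, $\limsup_{r\to0}\omega(r)/u_r\lesssim\epsilon$. \qed

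\section{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{main}]
The size of $L_\eps$ was found in the proof of Proposition~\ref{apriori}. Below, $U$ is bounded, open and convex.

\step{Step 1 (Finite volumes)} By superadditivity and concentration, $F(U)$ is bounded in $L^2(\P)$ uniformly in $\ell$. Superadditivity and Lemma~\ref{cut}(b) with $s\sim r_0$ also give
\begin{equation}\label{density}
\E F(B_L)/|B_L|\to f\quad\text{as }L\to\infty,\text{ uniformly in }\ell .
\end{equation}
By \eqref{super}, $F$ is supermodular in the domain. So $k\mapsto\E F(U+[0,k\ell]e)$ is convex and increasing for each lattice direction $e$. Being locally bounded, it is locally Lipschitz in $k\ell$. Hence
\begin{equation}\label{domain}
\E F(U+B_h)-\E F(U)\le C(U)(h+\ell)\qquad\text{for }h\le1 .
\end{equation}
The derivative of $F(U)$ with respect to a constant field exists almost surely, so all maximizers have the same area. By \eqref{super} the maximizer $M(U)$ is then unique, increasing in $U$, and disjoint from $\bar M(U)$.

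\step{Step 2 (One number orders two models)} Consider two sequences of models, possibly dilated by factors in $[1,2]$. Put $\beta(s):=t_s^{1/4}(\tau_0(s)-\tau_1(s))$. We claim:
\begin{equation}\label{order}
\text{if }\limsup_{\ell\to0}\beta(r)\le-\epsilon<0\text{ for arbitrarily small }r,\text{ then }\E(F_1(U)-F_0(U))_+\to0 .
\end{equation}
We may argue along subsequences, with such scales $r_n\to0$ and much smaller cut-offs. We first find scales $s=s_n\to0$ such that, with probability tending to one,
\begin{equation}\label{meso}
D_0(x,y)\le D_1(x,y)\quad\text{for all }x,y\in\overline U\text{ with }R\le|x-y|\le3R,\qquad R:=t_s^3s .
\end{equation}
Cut a geodesic of model $1$ into chords of length exactly $s$. The last, shorter piece contributes $O(t^{3/4}s)=o(u_R)$. By \eqref{sub}, Lemma~\ref{greedy}(a) and Proposition~\ref{iso}, the average of $\Delta_s$ along the geodesic is at most $\beta(s)+C$. This proves \eqref{meso} with $s=r_n$ if $\beta(r_n)\to-\infty$.

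Otherwise we may assume that $\beta(2^{-k}r_n)\to\beta_k$ for all $k$, with $\beta_0\le-\epsilon$. The same bound on averages, for geodesics of either model at scale $r_n$, shows that $|\beta_k-\beta_0|\le C$. Let $b:=\liminf\beta_k$. By Proposition~\ref{iso}, $\beta_k$ is the limiting mean of $\Delta$ in every direction. Proposition~\ref{rigid}, with the models exchanged, gives $\Delta\ge b-o(1)$ in all directions and at all scales $2^{-k}r_n$. In particular $b\le-\epsilon$.

Now choose $s=2^{-k}r_n$ with $\beta_k$ close to $b$. On chords of length $s$, the function $V:=(\Delta_s-b)_+$ then has small mean. By Lemma~\ref{reg}(c), its supremum over a box is small in probability, and it has bounded $\|\cdot\|_*$. So for any $\epsilon'>0$ we can arrange $\E e^{V(B)/\epsilon'}\le2$. By Lemma~\ref{greedy}(a), the average of $\Delta_s$ is at most $b+C\epsilon'<0$. This proves \eqref{meso}.

Let $M\subset U$ be a polygonal near-maximizer for model $1$. Cut its boundary at scale $R$ as in Proposition~\ref{apriori}(d). Delete the arcs that are whole loops, and replace the others by geodesics of model $0$. By \eqref{concat} and \eqref{meso}, the winding number $w$ of the new loops satisfies
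\[
\int w\zeta_0-\int\Phi_0(\nabla w)\ge F_1(U)-o(1).
\]
By Proposition~\ref{apriori}(a) and (d), $\|w-1_M\|_1\lesssim R\Sigma t_R^{-3/4}\lesssim t_R^{-3/16}|U|\to0$.

Expand the left-hand side by the coarea formula. The level set $\{w\ge1\}$ contributes at most $F_0(U+B_{CR})$. The other bounded level sets have total area at most $\|w-1_M\|_1$. Apply Proposition~\ref{apriori}(d) to them, for $\pm\zeta_0$, at a small \emph{fixed} scale. With probability close to one, they contribute $o(1)$. Now \eqref{order} follows from \eqref{domain}.

\step{Step 3 (Convergence of the energy)} Let $\mathsf A$ and $\mathsf B$ be any two sequences of models, and let $\lambda>1$ be close to $1$. The dilation $\mathsf A^\lambda$ has tension $\tau_{\mathsf A}(\cdot/\lambda)$ and energy density $1/\lambda$. Also $\E F_{\mathsf A^\lambda}(U)=\lambda\E F_{\mathsf A}(U/\lambda)$. Pass to a subsequence along which $\tau_{\mathsf A}(\lambda^{-k})\to a_k$ and $\tau_{\mathsf B}(\lambda^{-k})\to a_k'$ for all large $k$.

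Since $a_k\gtrsim(k\log\lambda)^{3/4}$, there is $\epsilon>0$ with $a_{k+2}\ge a_{k+1}+2\epsilon k^{-1/4}$ for infinitely many $k$. On the other hand, $\max(a_k,a_k')\le a_{k+1}+\epsilon k^{-1/4}$ for all large $k$. Otherwise \eqref{order} and \eqref{density} would give $1\le1/\lambda$. So \eqref{order} applies with $\mathsf A^{\lambda^2}$ as model $0$, and with either $\mathsf A$ or $\mathsf B$ as model $1$, once the roles are taken in the order of their tensions: $\mathsf A^{\lambda^2}$ has the larger tension and hence the smaller gain. That is,
\[
\E(F_{\mathsf A^{\lambda^2}}-F_{\mathsf A})_+\to0,\qquad\E(F_{\mathsf A^{\lambda^2}}-F_{\mathsf B})_+\to0 .
\]
Together with \eqref{domain} this yields
\[
\E(F_{\mathsf A}-F_{\mathsf B})_+\le\E F_{\mathsf A}-\E F_{\mathsf A^{\lambda^2}}+o(1)\le C(U)(\lambda-1)+o(1).
\]
Let $\lambda\to1$ and exchange $\mathsf A$ and $\mathsf B$. As the sequences were arbitrary, $F(U)$ converges in $L^1(\P)$ to a limit that does not depend on the model.

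\step{Step 4 (Convergence of the maximizer)} For $\varphi\in L^2$ and $h>0$,
\[
\frac{F[\xi]-F[\xi-h\varphi]}h\le\int_{M(U)}\Pi\varphi\le\frac{F[\xi+h\varphi]-F[\xi]}h .
\]
By the Cameron--Martin theorem, both sides converge in probability. Their difference has mean $O(h)$ uniformly in $\ell$, because $F$ is bounded in $L^2(\P)$. So $\int_{M(U)}\varphi$ converges in probability. By Proposition~\ref{apriori}(d), the laws of $1_{M(U)}$ are tight in $L^1(U)$. Hence $1_{M(U)}$ converges in $L^1(U)$, in probability, to an indicator $1_{M_*(U)}$. This proves (iii).

\step{Step 5 (Infinite volume)} We follow \cite{AW}, with Lemma~\ref{cut} as a boundary estimate that is uniform in $\ell$. Let $\mathcal D(U):=U\setminus(M(U)\cup\bar M(U))$. The limiting densities $\lim_\ell\E|\mathcal D(Q_L)|/L^2$ decrease along dyadic $L$ to some $q$. The set $\mathcal D(Q_L)$ is contained in the union of the corresponding sets of its subsquares, whose areas obey a law of large numbers. So $|\mathcal D(Q_L)|/L^2\to q$ in $L^1(\P)$, as $\ell\to0$ and then $L\to\infty$.

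Put $\Psi:=F(Q_L)-\bar F(Q_L)-\int_{Q_L}\zeta$. Use \eqref{dress}, with a small fixed $s$, to obtain a set $N\supset Q_L$ within distance $O(s)$ of $Q_L$. By \eqref{super}, $\G(N\setminus\bar M(Q_L))\ge\G(N)+\bar F(Q_L)$. Cut this set back into $Q_L$ by four applications of Lemma~\ref{cut}(a). We get $\Psi\ge-\mathcal K$, where $\E\mathcal K\le CL$ and $\mathcal K$ is independent of the noise in $Q_{L-1}$.

Let $\psi(x)$ be the mean of $\Psi/L$ given that the standard Gaussian $\xi(Q_{L-1})/(L-1)$ equals $x$. It is odd and at least $-C$, so $|\psi|\le C$. The gradient of $\Psi$ is $-\Pi1_{\mathcal D(Q_L)}$, so $\psi'\to-q$ in $L^1_{\rm loc}(\R)$. This forces $q=0$. By monotonicity and averaging over translations, $\lim_L\lim_\ell\E|\mathcal D(Q_L)\cap B_R|=0$ for every $R$.

Define $m_*=1$ on $\bigcup_LM_*(Q_L)$, and $m_*=-1$ on $\bigcup_L\bar M_*(Q_L)$. These sets partition the plane up to a null set. By \eqref{super} and uniqueness, every local minimizer equals $1$ on $M(Q_L)$ and $-1$ on $\bar M(Q_L)$. This proves (i).

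The image of a model under an isometry is again a model, and so it has the same limit. This gives the covariance in (ii); the change of sign is clear. For large $L$, each of $M_*(Q_L)$ and $\bar M_*(Q_L)$ has positive area with positive probability. Separated squares are independent, so both phases have infinite area.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By Section~\ref{lattice} and \eqref{super}, the rescaled ground state equals $1$ on $M(Q)$ and $-1$ on $\bar M(Q)$ for every lattice square $Q$. So it converges to $m_*$ by Step 5. It is unique \cite{AW}, hence stationary. Its two-point function therefore converges to $\E\int_{Q_1}m_*(y)m_*(y+x)\,dy$. This function is continuous, equals $1$ at the origin, and is radial by (ii). It vanishes at infinity because $m_*$ is centered and is a limit of local functions of $\xi$.
\end{proof}

\end{document}
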